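\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}

\begin{document}

\title{On the Post-Newtonian Expansion of Isolated Systems to All Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an arbitrary Newtonian motion of isolated polytropic fluid bodies which is smooth in Makino's variables on a time interval $[0,T]$. We show that it is the limit of a family of exact solutions of the Einstein--Euler equations, with asymptotically flat data, which exist on all of $[0,T]$ and are {\sl initialized to all orders}: every derivative stays bounded as the inverse speed of light $\eps$ tends to zero. The family has complete asymptotic expansions in the functions $\eps^n\log^k\eps$, both in the near zone and in the wave zone. Earlier existence theorems for isolated systems reach the first post-Newtonian order, and the second has been announced.

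We then identify the leading radiative terms of these solutions. The emitted wave is given by Einstein's quadrupole formula, and at order $\eps^5$ the fluid is acted upon by the Burke--Thorne reaction force. No smallness or symmetry of the Newtonian motion is assumed. The results concern finite times and do not reach null infinity.
\end{abstract}

\section{Introduction}

The post-Newtonian method computes the motion of an isolated system, and the waves it emits, as a series in $\eps=1/c$. For this series to say something about general relativity there must be exact solutions of Einstein's equations, at least one family for each Newtonian motion, to which it is asymptotic. Our aim is to construct such families, to all orders at once, for a class of fluid bodies.

At the formal level the series is well understood. Radiation reaction enters at order $\eps^5$ \cite{Bu,CE,Th}. The coefficients eventually stop decaying at infinity \cite{Re92a}, and the series has to be matched to a second one, valid in the wave zone. This can be done to every order, at the price of logarithms \cite{BD86,PB}.

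Much less is known about exact solutions. Frittelli and Reula \cite{FR} treated the Newtonian limit as a problem with different time scales \cite{BK}. Setting boundary terms aside, they obtained an a priori estimate on a bounded region which is uniform in $\eps$. They also carried out the first step of {\sl initialization}, the choice of data whose time derivatives stay bounded as $\eps\to0$. They left open whether the higher steps can be carried out for asymptotically flat data, and they proposed a rigorous treatment of radiation reaction as a further problem.

Asymptotically flat families with a Newtonian limit were constructed by Rendall \cite{Re94} for collisionless matter and by Oliynyk \cite{Ol07} for fluids. Oliynyk then reached the first post-Newtonian order, $\eps^2$ \cite{Ol09}, and announced the second, $\eps^4$ \cite{Ol12}. On the torus he reached any given finite order \cite{Ol10}, and remarked that this does not seem possible in the asymptotically flat case. As for radiation, Amorim, Andr\'easson and Kunze \cite{AAK} derive the quadrupole formula with error bounds for the Einstein--Vlasov system, under hypotheses which, as they point out, are not known to be met by any solution. Related results for electromagnetism and scalar gravity are in \cite{Ba,BKRR}.

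For the fluid model of \cite{Ol07,Ol09} we prove the following. The precise statements are Theorems 1 and 2.

\medskip
{\sl Every smooth Newtonian solution with compactly supported density is, on any closed interval on which it exists, the limit of a family of relativistic solutions with asymptotically flat data which is initialized to all orders. This family has complete expansions in $\eps^n\log^k\eps$ in the near zone and in the wave zone, and it obeys the quadrupole formulae for the emitted wave, for the reaction force and for the loss of energy.}
\medskip

The main point is that we do not solve the initialization conditions one after another. We give the system an artificial past, in which the sources of the six spatial components of the field are switched on smoothly, and we take for these components the retarded solution. The other four components are obtained from the constraints on each time slice. Einstein's equations fail while the sources are being switched on. But in this mixed system the error in the gauge condition obeys an {\sl elliptic} equation, so it keeps no memory of that period.

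Several ingredients are borrowed. The elliptic form of the constraints is Lottermoser's \cite{Lo}, and the fluid variables are those of Makino \cite{Ma} and Rendall \cite{Re92b}. Matching two zones goes back to Burke \cite{Bu}. Solving alternately in the two zones within a class of polyhomogeneous functions, and then correcting to an exact solution, is a standard method of singular analysis, which Hintz \cite{Hi} has applied to Einstein's equations in the problem of small black holes.

The paper is arranged in the following way.

In the second section we introduce a class of functions with two length scales and show that the Newtonian and the retarded potential preserve it.

In the third section we write the Einstein--Euler equations, first in hyperbolic and then in hyperbolic--elliptic form.

In the fourth section we derive an energy estimate, uniform in $\eps$, which turns approximate solutions into exact ones.

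In the fifth section we carry out the initialization and prove Theorem 1.

In the sixth section we compute the radiative terms and prove Theorem 2.

In the seventh section we summarize and discuss the limits of the results. Two elementary linear problems are solved in the appendix.

\section{Potentials with Different Length Scales}

We consider families of smooth functions on $J\times\mathbb R^3$, $J=[-1,T]$, indexed by small $\eps>0$. We put
\[
y=\eps x,\qquad r=(1+|x|^2)^{1/2},\qquad \sigma=(1+|y|^2)^{1/2},
\]
so that $\eps r\le\sigma$. Bounded $x$ is the {\sl near zone}, and $|y|$ of order one is the {\sl wave zone}. The symbol $\nabla$ without an index is the spatial gradient. An estimate containing $\delta$ is meant to hold for every small $\delta>0$. We fix a smooth function $\theta$ on $\mathbb R^3$ which vanishes on the unit ball and equals one outside the ball of radius two.

Let $\cS^m$ be the space of families such that, for all $j$ and $\beta$,
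\begin{equation}
|\p_t^j\nabla^\beta f|\le C_{j\beta\delta}\,(\sigma/\eps)^\delta\,\sigma^{-m}\,r^{-|\beta|}. \label{S}
\end{equation}
A family is {\sl negligible} in $\cS^m$ if it lies in $\eps^N\cS^m$ for every $N$.

We say that a function has {\sl degree $p$ at infinity} if it is asymptotic there, with all derivatives, to a series of terms
\[
|x|^q\log^k|x|\;g(t,x/|x|),\qquad q=p,\,p-1,\dots,
\]
with $g$ smooth and with finitely many terms for each integer $q$. {\sl Degree $p$ at the origin} is defined in the same way, with $q=p,\,p+1,\dots$. Leading terms are allowed to vanish.

Let $\cA$ consist of the smooth functions $a(t,x)$ of degree $0$ at infinity. Let $\cB^m$ consist of the functions $b(t,y)$, smooth for $y\ne0$ and of degree $0$ at the origin, for which $\p_t^j\nabla^\beta b=O(|y|^{-m-|\beta|+\delta})$ at infinity. An {\sl elementary} family is a product
\begin{equation}
\eps^n\log^k\eps\;a(t,x)\,b(t,\eps x),\qquad n,k\ge0,\quad a\in\cA,\quad b\in\cB^m, \label{elem}
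\end{equation}
in which either $a$ vanishes near $x=0$ or $b$ is smooth at $y=0$. It lies in $\cS^m$. We define $\cP^m$ as the space of families which, for every $N$, equal a finite sum of elementary families modulo $\eps^N\cS^m$.

We shall use four properties of these spaces.

1.) $\cP^m\cP^{m'}\subset\cP^{m+m'}$. The operators $\p_t$ and $r\nabla$ preserve $\cP^m$, and multiplication by $\eps r=(\eps+x\cdot y)/r$ maps $\cP^m$ into $\cP^{m-1}$. This is checked directly on (\ref{S}) and (\ref{elem}).

2.) If $f\in\cP^1$, a smooth function of $\eps f$ lies in $\cP^0$, by Taylor's formula. The function may also depend smoothly on $\eps$ and on a fixed smooth function of $(t,x)$ with compact support.

3.) Given $f_n\in\cP^m$, there is $f\in\cP^m$ with $f-\sum_{n<N}\eps^nf_n\in\eps^N\cP^m$ for all $N$. This is Borel's construction: one cuts off the $n$-th term to a sufficiently small range of $\eps$.

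4.) Every $f\in\cP^m$ has two asymptotic expansions,
\begin{equation}
f(t,x)\sim\sum_{n,k}\eps^n\log^k\eps\;f_{nk}(t,x),\qquad
f(t,y/\eps)\sim\sum_{n,k}\eps^n\log^k\eps\;f^{nk}(t,y), \label{exp}
\end{equation}
with $n\ge0$ and finitely many $k$ for each $n$. They hold with all derivatives, on compact sets of $x$ and on compact sets of $y\neq0$ respectively. The coefficient $f_{nk}$ has degree $n$ at infinity. The coefficient $f^{nk}$ has degree $-n$ at the origin and is $O(|y|^{-m+\delta})$ at infinity. The expansions {\sl match}: expanding the $f_{nk}$ at infinity and the $f^{nk}$ at the origin gives the same double series. For (\ref{elem}) all this follows by expanding $b$, or $a$, or both. A remainder in $\eps^N\cS^m$ does not affect the terms with $n<N$ of either expansion.

We now turn to the Newtonian and retarded potentials,
\[
\cN f=\int\frac{f(t,x')}{|x-x'|}\,dx',\qquad
\cG f=\int\frac{f(t-\eps|x-x'|,x')}{|x-x'|}\,dx'.
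\]
We apply $\cG$ only to families which vanish in a fixed neighborhood of $t=-1$, and extend these by zero to earlier times. With $\Box=\Delta-\eps^2\p_t^2$ we have $\Delta\cN f=\Box\cG f=-4\pi f$. The fact we need is:

\medskip
{\bf (A)} {\sl $\cN$ maps $r^{-2}\cP^1$ into $\cP^1$, and $\cG$ maps $r^{-2}\cP^1$ into $\cP^3$. The same holds with $\cS$ in place of $\cP$.}
\medskip

We begin with $\cS$. For $0<a<1$ one has
\begin{equation}
\cN(r^{-2-a})\le C_a\,r^{-a}. \label{kernel}
\end{equation}
If $f\in r^{-2}\cS^1$ then $|f|\le C\eps^{-\delta}(\eps r)^{-a}r^{-2}$ for $0<a\le1-\delta$. We use (\ref{kernel}) with $a=\delta$ at points where $|y|\le1$, and with $a=1-\delta$ elsewhere. This gives the bound (\ref{S}) with $m=1$, $\beta=0$ for both potentials, since both commute with $\p_t$. The spatial derivatives of $\cN f$ are then bounded by interior elliptic estimates on balls of radius $r/2$. Where $|y|\le4(T+1)$ the same argument applies, by induction on $|\beta|$, to $\Delta\cG f=-4\pi f+\eps^2\p_t^2\cG f$, because there $\eps\le Cr^{-1}$. Where $|y|\ge2(T+1)$ the retarded integral extends only over $|x-x'|\le(T+1)/\eps\le|x|/2$. There we put all derivatives on $f$, and the integration turns the factor $r^{-2}$ into $C\eps^{-2}r^{-2}\le C\sigma^{-2}$. This gives $m=3$.

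For $\cP$ we treat both cases together, writing $\Box_\lambda=\Delta-\lambda\eps^2\p_t^2$ with $\lambda=0$ or $1$. It is enough to find, for each elementary product $ab$ with $b\in\cB^1$, a family $v\in\cP^{1+2\lambda}$ such that
\begin{equation}
\Box_\lambda v-r^{-2}ab\in\eps\,r^{-2}\cP^1. \label{gain}
\end{equation}
Indeed, repeating this $N$ times leaves an error in $\eps^Nr^{-2}\cS^1$, whose potential has just been estimated, while the potential of $\Box_\lambda v$ is $-4\pi v$ by uniqueness. When $\lambda=1$ we first multiply $a$ by a cutoff in $t$, and then everything below vanishes near $t=-1$.

We first solve in the near zone. Write $b=(1-\theta(y))b_0+b_1$, where $b_0$ collects the terms of $b$ with $q=0$, so that $b_1$ has degree $1$ at the origin. The product $a(t,x)b_0(t,\eps x)$ is a polynomial in $\log\eps$ with coefficients in $\cA$. By part (a) of the appendix there is another such polynomial $v_0$ with $\Delta v_0=r^{-2}ab_0$. Then
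\begin{align*}
\Box_\lambda\big((1-\theta(y))v_0\big)&=(1-\theta(y))\,r^{-2}ab_0-2\eps(\nabla\theta)(y)\cdot\nabla v_0\\
&\quad-\eps^2(\Delta\theta)(y)\,v_0-\lambda\eps^2(1-\theta(y))\,\p_t^2v_0 .
\end{align*}
Since $\eps r^2=\eps+x\cdot y$ and $\eps^2r^2=\eps^2+|y|^2$, the last three terms are, modulo $\eps r^{-2}\cP^1$, sums of products $r^{-2}a'b'$ with $b'$ smooth and vanishing at $y=0$. We are therefore reduced to the case in which $b$ has degree $1$ at the origin.

In that case we solve in the wave zone. Write $r^{-2}a=\theta(x)|x|^{-2}a_0+r^{-2}a_1$, where $a_0$ collects the terms of $a$ with $q=0$, so that $a_1$ has degree $-1$ at infinity. We can write $b=y\cdot c$ with $c\in\cB^1$, and with $c$ smooth if $b$ is. Hence $a_1b=\eps\,(xa_1)\cdot c\in\eps\cP^1$. The remaining term is $\eps^2\theta(x)f(t,y)$, where $f$ is a polynomial in $\log\eps$ whose coefficients have degree $-1$ at the origin and decay as in $\cB^3$. By part (b) of the appendix, $(\Delta_y-\lambda\p_t^2)(V_0+V_1)=f$, with $V_0$ smooth and $V_1$ of degree $1$ at the origin. For $v=V_0(t,y)+\theta(x)V_1(t,y)$ we get
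\[
\Box_\lambda v-\eps^2\theta(x) f=\eps^2(1-\theta(x))\,(\Delta_y-\lambda\p_t^2)V_0+[\Delta,\theta(x)]\,V_1 .
\]
The right side is supported in $|x|\le2$ and lies in $\eps\cP^1$. This proves (\ref{gain}), and with it (A).

\section{The Hyperbolic--Elliptic System}

\subsection{Variables and Equations}

We set Newton's constant equal to one and use coordinates $x^0=t/\eps$, $x^i$. Thus $\p_0=\eps\p_t$, and $\p$ stands for $(\p_0,\nabla)$. With $\eta={\rm diag}(-1,1,1,1)$ we define $u^{\mu\nu}$ and $h^\mu$ by
\[
\fg^{\mu\nu}=\sqrt{|g|}\,g^{\mu\nu}=\eta^{\mu\nu}-4\eps^2u^{\mu\nu},\qquad h^\mu=\p_\nu u^{\mu\nu}.
\]
The coordinates are harmonic when $h=0$. Up to terms quadratic in $\eps^2u$,
\begin{equation}
\begin{gathered}
g_{00}=-1+2\eps^2(u^{00}+u^{kk}),\qquad g_{0i}=-4\eps^2u^{0i},\\
g_{ij}=\delta_{ij}+4\eps^2u^{ij}+2\eps^2\delta_{ij}(u^{00}-u^{kk}).
\end{gathered}\label{metric}
\end{equation}
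Einstein's equations are $E^{\mu\nu}=0$, where
\begin{align}
E^{\mu\nu}&\equiv-\frac{|g|}{2\eps^2}\big(G^{\mu\nu}-8\pi\eps^2T^{\mu\nu}\big)
=F^{\mu\nu}+\fg^{\mu\nu}\p_\lambda h^\lambda-2\,\fg^{\lambda(\mu}\p_\lambda h^{\nu)},\label{E}\\
F^{\mu\nu}&=\Box u^{\mu\nu}+4\pi\tau^{\mu\nu},\nonumber\\
4\pi\tau^{\mu\nu}&=4\pi|g|T^{\mu\nu}-4\eps^2u^{\kappa\lambda}\p_\kappa\p_\lambda u^{\mu\nu}+\eps^2\Lambda^{\mu\nu}.\label{tau}
\end{align}
This is the usual relaxed form; see \cite{PB}, or section 2 of \cite{Ol12}, whose variable is $-u$. The term $\Lambda^{\mu\nu}$ is a Lorentz covariant quadratic form in $\p u$, with coefficients which are smooth functions of $\eps^2u$. We need only one of its values. If the coefficients are taken at $\eps^2u=0$, and the only nonzero derivatives are $\p_iu^{00}=\p_iU$, then
\begin{equation}
\Lambda^{ij}=\p_iU\p_jU-\tfrac12\delta_{ij}|\nabla U|^2. \label{Lambda}
\end{equation}

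We recall two classical facts \cite{CB}. The constraints $E^{0\nu}$ contain no second time derivatives of $u$. And if $F^{\mu\nu}=0$ and $\nabla_\mu T^{\mu\nu}=0$, while $h$ and $E^{0\nu}$ vanish at $t=0$, then $h$ solves a homogeneous wave equation with zero data, so that $h=0$ and Einstein's equations hold.

\subsection{The Fluid}

We fix an integer $\ell\ge2$ and a constant $\kappa>0$, and express density and pressure through Makino's variable $\alpha$:
\[
\rho=\kappa\alpha^\ell,\qquad p=\frac{\rho\,\alpha^2}{\ell(\ell+2)} .
\]
This is a polytrope with exponent $1+2/\ell$, for instance $2$, $5/3$ or $4/3$. Let $v^i=dx^i/dt$ be the fluid velocity, and put
\begin{gather*}
V^\mu=(1,\eps v^i),\qquad \gamma^{-2}=-g_{\mu\nu}V^\mu V^\nu,\qquad P^{\mu\nu}=g^{\mu\nu}+\gamma^2V^\mu V^\nu,\\
T^{\mu\nu}=\rho\gamma^2V^\mu V^\nu+\eps^2pP^{\mu\nu},\qquad D=\p_t+v\cdot\nabla,\qquad q=1+\frac{\eps^2\alpha^2}{\ell(\ell+2)} .
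\end{gather*}
Projecting $\nabla_\mu T^{\mu\nu}=0$ along $V$ and orthogonally to it, and cancelling powers of $\alpha$, we get
\begin{equation}
\begin{aligned}
q^{-2}D\alpha+\frac{\alpha}{\ell q}\Big(P^\mu{}_j\,\p_\mu v^j+\eps^{-1}P^\mu{}_\nu\Gamma^\nu_{\mu\lambda}V^\lambda\Big)&=0,\\
\gamma^2P_{ij}Dv^j+\frac{\alpha}{\ell q}P^\mu{}_i\,\p_\mu\alpha+\eps^{-2}\gamma^2P_{i\nu}\Gamma^\nu_{\mu\lambda}V^\mu V^\lambda&=0 .
\end{aligned}\label{euler}
\end{equation}
Conversely, $\nabla_\mu T^{\mu\nu}$ is a combination of the left sides with smooth coefficients. The Christoffel symbols carry a factor $\eps^2$, so for $w=(\alpha,v)$ these equations have the form
\[
A^0\p_tw+A^k\p_kw=B\cdot\p u .
\]
Here $A^0$, $A^k$ and $B$ are smooth functions of $(\eps,w,\eps^2u)$, the matrices $A^0$ and $A^k$ are symmetric, and $A^k$ vanishes at $w=0$. At $\eps=0$, $A^0$ is the identity and, by (\ref{metric}), $B$ is the constant matrix $B_0$ given by
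\begin{equation}
B_0\cdot\p u=\big(0,\ \p_i(u^{00}+u^{kk})+4\,\p_0u^{0i}\big). \label{B0}
\end{equation}
The Newtonian equations are
\begin{equation}
D\alpha+\frac\alpha\ell\,\nabla\!\cdot v=0,\qquad Dv+\frac\alpha\ell\nabla\alpha=\nabla\cN\rho. \label{newton}
\end{equation}

{\sl From now on we fix a smooth solution $(\alpha_0,v_0)$ of (\ref{newton}) on $[0,T]\times\mathbb R^3$, with $v_0$ bounded and with $\alpha_0\ge0$ of compact support $K$.}

The set $K$ is a union of flow lines of $v_0$. Take a closed ball whose interior contains the support of $\alpha_0(0)$, let $\Omega$ be the spacetime region it sweeps out under the flow, and choose $R$ so that $|x|<R$ on $\Omega$.

The velocity has no meaning in the vacuum, and, much as in \cite{Ol12}, we cut it off there. Let $\zeta(x)$ be a cutoff equal to one for $|x|\le R$ and supported in $|x|\le2R$. Put $w_0=(\alpha_0,\zeta v_0)$, and extend $w_0$ to $t\in J$ in any smooth way, keeping its support in $|x|\le2R$. Let $\rho_0$ and $p_0$ be its density and pressure, let $U=\cN\rho_0$, and let $e^{\mu\nu}=\delta^\mu_0\delta^\nu_0$. We replace (\ref{euler}) by
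\begin{equation}
\cM\equiv A^0\p_tw+A^k\p_kw-\zeta B\cdot\p u-f_0=0, \label{M}
\end{equation}
where $f_0(t,x)$ is defined by requiring that $(w_0,Ue)$ be a solution at $\eps=0$.

For $t\ge0$ the term $f_0$ vanishes in $|x|\le R$, and its $\alpha$ component vanishes everywhere. Hence for $t\ge0$ the sign and the support of $\alpha$ are carried by the flow of $v$, and (\ref{M}) implies $\nabla_\mu T^{\mu\nu}=0$ as long as this support stays in $|x|<R$. For $|x|>2R$ equation (\ref{M}) gives $|\p_tw|\le C|w||\nabla w|$, so $w$ remains zero there.

Let $L$ be the linearization at $w_0$ of the system (\ref{newton}), with the force multiplied by $\zeta$ and moved to the left side. For a variation $w'=(\alpha',v')$ we write $\rho'=\kappa\ell\alpha_0^{\ell-1}\alpha'$. The operator $L$ is independent of $\eps$. It is symmetric hyperbolic apart from the term $-\zeta\nabla\cN\rho'$, which is bounded on every Sobolev space $H^s$. So for smooth $f$ supported in $|x|\le2R$ the problem
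\begin{equation}
Lw'=f,\qquad w'(0)=0 \label{lin}
\end{equation}
has a unique smooth solution on $J$, supported in the same ball and depending continuously on $f$. If for $t\geq0$ the $\alpha$ component of $f$ vanishes outside $K$, so does $\alpha'$, which there solves a homogeneous transport equation.

We denote by $\cP_c$ the elements of $\cP^1$ supported in $|x|\le2R$. They are just the families with this support which have a near zone expansion. Therefore $f\in\cP_c$ in (\ref{lin}) implies $w'\in\cP_c$.

\subsection{Elimination of Time Derivatives}

We split $u$ into $\phi^\mu=u^{0\mu}$ and $\psi^{ij}=u^{ij}$. A hat on an expression means that all time derivatives of $\phi$ have been removed by repeated use of the substitutions
\[
\p_0\phi^0\to-\p_i\phi^i,\qquad \p_0\phi^i\to-\p_j\psi^{ij}.
\]
The hat changes nothing if $h$ vanishes identically. We have
\begin{equation}
\begin{aligned}
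\hat F^{ij}&=\Box\psi^{ij}+4\pi\hat\tau^{ij},\\
\hat F^{0i}&=\Delta\phi^i+\p_0\p_j\psi^{ij}+4\pi\hat\tau^{0i},\\
\hat F^{00}&=\Delta\phi^0-\p_i\p_j\psi^{ij}+4\pi\hat\tau^{00}.
\end{aligned}\label{hat}
\end{equation}
Let $\chi(t)$ be smooth, zero for $t\le-1/2$ and one for $t\ge0$. We define a map $\Psi(w,u)=(\check\phi,\check\psi)$ by
\begin{equation}
\begin{gathered}
\check\psi^{ij}=\cG(\chi\hat\tau^{ij}),\\
\check\phi^i=\cN\Big(\hat\tau^{0i}+\frac1{4\pi}\p_0\p_j\check\psi^{ij}\Big),\qquad
\check\phi^0=\cN\Big(\hat\tau^{00}-\frac1{4\pi}\p_i\p_j\check\psi^{ij}\Big),
\end{gathered}\label{Psi}
\end{equation}
where $\hat\tau$ is evaluated at $(w,u)$. Our hyperbolic--elliptic system is
\begin{equation}
u=\Psi(w,u),\qquad \hat\cM(w,u)=0,\qquad t\in J. \label{system}
\end{equation}
It implies $\hat F=0$ for $t\ge0$.

We shall look for $u$ in the space
\[
\cX=\{u:\ \phi\in\cP^1,\ \psi\in\cP^3\}.
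\]
Since $\p_0=r^{-1}(\eps r)\p_t$, property 1.) shows that for $u\in\cX$ the hatted first derivatives lie in $r^{-1}\cP^1$ and the hatted second derivatives in $r^{-2}\cP^1$. This is the reason for removing the time derivatives of $\phi$, which would decay too slowly. It follows that for $w\in w_0+\eps\cP_c$ and $u\in\cX$ we have
\begin{equation}
\hat\tau\in\rho_0e+\eps\,r^{-2}\cP^1,\qquad \Psi(w,u)\in Ue+\eps\cX,\qquad Ue\in\cX, \label{start}
\end{equation}
the last two by (A).

\section{The Energy Estimate}

In this section we show that the reduced equations $F=0$, $\cM=0$ are stable uniformly in $\eps$. We call a family on $[0,T]\times\mathbb R^3$ {\sl negligible in the Sobolev norms} if each of its time derivatives is $O(\eps^N)$ in $H^s(\mathbb R^3)$, uniformly in $t$, for all $N$ and $s$.

\medskip
{\bf (B)} {\sl Let $(w_*,u_*)$ be bounded on $[0,T]\times\mathbb R^3$ with all $(t,x)$ derivatives, uniformly in $\eps$, and let $w_*$ be supported in $|x|\le2R$. Suppose that $F(w_*,u_*)$ and $\cM(w_*,u_*)$ are negligible in the Sobolev norms. Then for small $\eps$ the solution $(w,u)$ of $F=0$, $\cM=0$ with the same Cauchy data is smooth on $[0,T]\times\mathbb R^3$, and $(w-w_*,u-u_*)$ is negligible in the Sobolev norms.}
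\medskip

Put $\bar w=w-w_*$ and $\bar u=u-u_*$. For fixed $\eps$, $(\bar w,\bar u,\p\bar u)$ solves a symmetric hyperbolic system with zero data. It therefore exists in every $H^s$ for a short time, and can be continued as long as its $H^4$ norm is bounded and the system stays uniformly hyperbolic \cite{Maj}. So we only need an a priori estimate. Fix $s\ge4$ and $N\ge1$, let
\[
X^2=\|\p\bar u\|_{H^s}^2+\eps^2\|\bar u\|_{L^2}^2+\|\bar w\|^2_{H^s},
\]
and consider an interval on which $X\le1$. There $u$, $\p u$, $w$ and $\nabla w$ are bounded pointwise, so $A^0$ is close to the identity and $\fg$ to $\eta$. The constants below do not depend on $\eps$.

Let $\bar T$ be the difference of the values of $|g|T^{\mu\nu}$ at $(w,u)$ and at $(w_*,u_*)$. Subtracting the equations, and using Moser's inequalities together with $\eps\|\bar u\|_{H^s}\le CX$, we find
\begin{align}
A^0\p_t\bar w+A^k\p_k\bar w&=f_1,& \|f_1\|_{H^s}&\le C(X+\eps^N),\label{d1}\\
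\fg^{\kappa\lambda}\p_\kappa\p_\lambda\bar u&=-4\pi\bar T+f_2,& \|f_2\|_{H^s}&\le C\eps(X+\eps^N).\label{d2}
\end{align}
The source $\bar T$ is supported in $|x|\le2R$. Since $|g|T$ is a smooth function of $(\eps,w,\eps^2u)$, and (\ref{d1}) bounds $\p_t\bar w$ in $H^{s-1}$,
\begin{equation}
\|\bar T\|_{H^s}\le C(\|\bar w\|_{H^s}+\eps X),\qquad \|\p_t\bar T\|_{H^{s-1}}\le C(X+\eps^N). \label{Tbar}
\end{equation}

We use the energies
\begin{align*}
E_f&=\sum_{|\beta|\le s}\int\nabla^\beta\bar w\cdot A^0\nabla^\beta\bar w,\\
E_g&=\frac12\sum_{|\beta|\le s}\int\Big(-\fg^{00}|\p_0\nabla^\beta\bar u|^2+\fg^{ij}\,\p_i\nabla^\beta\bar u\cdot\p_j\nabla^\beta\bar u\Big).
\end{align*}
The matrix $\p_tA^0$ is bounded, because $u$ enters it only through $\eps^2u$. So the usual estimate for (\ref{d1}) gives $\dot E_f\le C(X^2+\eps^{2N})$. The time derivative of $\eps^2\|\bar u\|^2_{L^2}$ is at most $2X^2$.

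In $\dot E_g$ every term acquires a factor $1/\eps$, from $\p_t=\eps^{-1}\p_0$. This does no harm for $f_2$, nor for the terms containing $\p\fg=O(\eps^2)$. The commutators $[\nabla^\beta,\fg^{\kappa\lambda}]\p_\kappa\p_\lambda\bar u$ are also harmless: after solving (\ref{d2}) for $\p_0^2\bar u$, they are bounded in $L^2$ by $C\eps^2(X+\eps^N)$. Thus
\[
\dot E_g\le4\pi\sum_{|\beta|\le s}\int\p_t\nabla^\beta\bar u\cdot\nabla^\beta\bar T+C(X^2+\eps^{2N}).
\]
The first term is singular, and we integrate it by parts in time. This plays the role that subtracting the Newtonian potential plays in \cite{Ol07}. The term equals
\[
\dot Y-4\pi\sum_{|\beta|\le s}\int\nabla^\beta\bar u\cdot\nabla^\beta\p_t\bar T,\qquad
Y=4\pi\sum_{|\beta|\le s}\int\nabla^\beta\bar u\cdot\nabla^\beta\bar T .
\]
In the integrals containing $\p_t\bar T$ we move one derivative onto $\bar u$ when $\beta\ne0$. When $\beta=0$ we use the compact support of $\bar T$ and $\|\bar u\|_{L^6}\le C\|\nabla\bar u\|_{L^2}$. By (\ref{Tbar}) these integrals are bounded by $C(X^2+\eps^{2N})$. In the same way
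\[
|Y|\le CX(\|\bar w\|_{H^s}+\eps X).
\]
Hence, for a large constant $C_1$ and small $\eps$, the quantity
\[
E_g-Y+\eps^2\|\bar u\|_{L^2}^2+C_1E_f
\]
is equivalent to $X^2$, and its time derivative is at most $C(X^2+\eps^{2N})$. Gronwall's inequality gives $X\le C\eps^N$. For small $\eps$ this improves the assumption $X\le1$, so the estimate holds up to $t=T$. The case $s=4$ gives existence, and the other values of $s$ give the remaining spatial estimates. Time derivatives are read off from the equations, each at the cost of a fixed power of $\eps$. This proves (B).

\section{Initialization}

We can now state our first result.

\medskip
{\bf Theorem 1.} {\sl Let $(\alpha_0,v_0)$ be a Newtonian solution as in section 3.2. For all small $\eps>0$ there is a smooth solution $(w,u)$ of the Einstein--Euler equations on $[0,T]\times\mathbb R^3$, in harmonic coordinates, with the following properties.

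1.) $w=w_0$ at $t=0$, and the density is nonnegative and supported in $|x|<R$. The data are asymptotically flat: at $t=0$, $\nabla^\beta u=O(|x|^{-1-|\beta|+\delta})$ and $\nabla^\beta\p_0u=O(|x|^{-2-|\beta|+\delta})$.

2.) All $(t,x)$ derivatives of $w-w_0$ and of $u-Ue$ are $O(\eps^{1-\delta})$, uniformly on $[0,T]\times\mathbb R^3$. In particular the data are initialized to all orders.

3.) Up to families all of whose derivatives are uniformly $O(\eps^N)$ for every $N$, $w$ lies in $w_0+\eps\cP_c$ and $u$ lies in $Ue+\eps\cX$. In particular both have the complete near zone and wave zone expansions (\ref{exp}), with coefficients independent of $\eps$.}
\medskip

We prove this in three steps. We solve (\ref{system}) up to negligible errors, we show that the gauge condition then holds up to negligible errors for $t\ge0$, and we correct the data so that (B) applies.

\subsection{The Approximate Solution}

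Suppose that for some $n\ge1$ we have $w\in w_0+\eps\cP_c$ and $u\in Ue+\eps\cX$ with
\begin{equation}
u-\Psi(w,u)=\eps^nd,\quad d\in\cX,\qquad\qquad \hat\cM(w,u)=\eps^nf,\quad f\in\cP_c. \label{ind}
\end{equation}
Suppose also that $w(0)=w_0(0)$, and that for $t\ge0$ the function $\alpha$ vanishes outside $K$, in which case so does the $\alpha$ component of $f$. By (\ref{start}) and the definition of $f_0$, all this holds for $n=1$ with $(w,u)=(w_0,Ue)$.

Let us add $\eps^n(w',u')$ to $(w,u)$, where $w'\in\cP_c$ and $u'\in\cX$. In (\ref{tau}) the field $u$ always comes with a factor $\eps^2$, and $|g|T=\rho e$ at $\eps=0$. So $\hat\tau$ changes by $\eps^n\rho'e$ modulo $\eps^{n+1}r^{-2}\cP^1$, and by (A) $\Psi$ changes by $\eps^n(\cN\rho')e$ modulo $\eps^{n+1}\cX$. We therefore put
\[
u'=-d+(\cN\rho')\,e .
\]
With this choice the new value of $\hat\cM$ is $\eps^n(f+Lw'+\zeta B_0\cdot\widehat{\p d})$ modulo $\eps^{n+1}\cP_c$. We determine $w'$ from
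\[
Lw'=-f-\zeta B_0\cdot\widehat{\p d},\qquad w'(0)=0 .
\]
Then (\ref{ind}) holds with $n+1$ in place of $n$. The condition on the support of $\alpha$ persists, because $B_0$ has no $\alpha$ component.

We sum the corrections by property 3.) of section 2 and call the result $(w_a,u_a)$. It lies in $(w_0+\eps\cP_c)\times(Ue+\eps\cX)$ and satisfies (\ref{ind}) for every $n$. In particular, for $t\ge0$, both $\hat F(w_a,u_a)$ and $\hat\cM(w_a,u_a)$ are negligible in $r^{-2}\cS^1$.

\subsection{The Gauge Condition}

We claim that $h=h(u_a)$, which lies in $\cS^1$, is negligible in that space for $t\in[0,T]$.

The expressions $\hat F^{0\nu}$ contain $\phi$ only through spatial derivatives of order at most two. Let $\mathcal D$ be their linearization with respect to $\phi$ at $(w_a,u_a)$. By (\ref{tau}) and (\ref{hat}),
\begin{equation}
\mathcal D=\Delta+\eps^2\big(c_2\nabla^2+c_1\nabla+c_0\big),\qquad c_j\in r^{j-2}\cS^0. \label{D}
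\end{equation}

Fix $t_0\in[0,T]$. Define $\tilde u$ near $t_0$ by keeping $\psi_a$, letting $\tilde\phi=\phi_a$ at $t_0$, and integrating the equations $h(\tilde u)=0$ in time, first for $\tilde\phi^i$ and then for $\tilde\phi^0$. For the pair $(w_a,\tilde u)$ we then have $E=F=\hat F$ and $\cM=\hat\cM$ identically. At $t=t_0$ every hatted expression takes the same value on $\tilde u$ as on $u_a$, and $\p_0(\phi_a-\tilde\phi)=h$. So at $t_0$ the chain rule gives
\begin{equation}
(\mathcal Dh)^\nu=\p_0\big[\hat F^{0\nu}(w_a,u_a)\big]-\p_0\big[E^{0\nu}(w_a,\tilde u)\big]. \label{Dh}
\end{equation}

We compute the last term from the Bianchi identity for the metric of $\tilde u$,
\[
\nabla_\mu\big(|g|^{-1}E^{\mu\nu}\big)=4\pi\nabla_\mu T^{\mu\nu}.
\]
It expresses $\p_0E^{0\nu}$ linearly through $E$, $\nabla E$ and $\nabla_\mu T^{\mu\nu}$. The last of these vanishes outside $K$, and in $|x|<R$ it is a linear combination of the components of $\cM$. At $t_0$ we may replace $E$, $\cM$ and the Christoffel symbols by the corresponding hatted expressions in $(w_a,u_a)$.

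After this replacement $\tilde u$ has disappeared from (\ref{Dh}). What is left is an identity, valid for every $t_0\in[0,T]$, which writes $\mathcal Dh$ as a linear combination of $\hat F$, $\nabla\hat F$, $\p_0\hat F$ and $\hat\cM$, evaluated at $(w_a,u_a)$, with coefficients in $\cS^0$. Hence $\mathcal Dh$ is negligible in $r^{-2}\cS^1$. Now
\[
-4\pi h=\cN\big(\mathcal Dh-\eps^2(c_2\nabla^2+c_1\nabla+c_0)h\big),
\]
and $\cN$ acts at fixed time. So by (A), if $h\in\eps^n\cS^1$ on $[0,T]$ then $h\in\eps^{n+2}\cS^1$ there. The claim follows by induction.

\subsection{The Constraints}

We now solve $\hat F^{0\nu}=0$ exactly at $t=0$. We replace $\phi_a(0)$ by $\phi_a(0)+\phi'$ and keep $w_a$ and $\psi_a$. By (\ref{kernel}) and Schauder estimates on balls of radius $r/2$, $\Delta$ is an isomorphism from the scaled H\"older space $C^{2,1/2}$ with decay $r^{-3/4}$ onto $C^{0,1/2}$ with decay $r^{-11/4}$. The equation has the form
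\[
\Delta\phi'=-\hat F^{0\,\cdot}(w_a,u_a)+\mathcal R(\phi').
\]
Here $\mathcal R(0)=0$, and by (\ref{tau}) $\mathcal R$ has Lipschitz constant $O(\eps^{2-\delta})$ on the unit ball, as a map between these spaces. The first term on the right is $O(\eps^N)$ for every $N$. The contraction principle therefore gives, for small $\eps$, a solution whose norm is $O(\eps^N)$ for every $N$.

The principal part of the equation is a small perturbation of $\Delta$, so the same Schauder estimates give $\nabla^\beta\phi'=O(\eps^Nr^{-3/4-|\beta|})$ for all $\beta$. Apart from compactly supported terms, each term of $\mathcal R(\phi')$ contains $\phi'$, a second factor $u_a$ or $\phi'$, and two derivatives. Hence $\mathcal R(\phi')$ is $O(\eps^Nr^{-7/2})$, with corresponding bounds on its derivatives. By (A), $\phi'$ is negligible in $\cS^1$.

Let $w_*=w_a$ and $\psi_*=\psi_a$. Define $\phi_*$ on $[0,T]$ by integrating $h(u_*)=0$ from $\phi_*(0)=\phi_a(0)+\phi'$. Then
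\[
\phi_*^i-\phi_a^i=\phi'^{\,i}-\frac1\eps\int_0^th^i,\qquad
\phi_*^0-\phi_a^0=\phi'^{\,0}-\frac1\eps\int_0^t\big(h^0+\p_i(\phi_*^i-\phi_a^i)\big),
\]
where $h=h(u_a)$, and these differences are negligible in $\cS^1$. Since $h(u_*)=0$, we have $F=\hat F$ and $\cM=\hat\cM$ at $(w_*,u_*)$. Both are negligible in $r^{-2}\cS^1$, and so in the Sobolev norms. Moreover $E^{0\nu}=\hat F^{0\nu}=0$ at $t=0$.

We apply (B), and obtain a solution $(w,u)$ of the reduced equations whose data satisfy the constraints and the gauge condition. Its velocity tends uniformly to $\zeta v_0$, so for small $\eps$ the support of $\alpha$ stays in $|x|<R$. Thus $\nabla_\mu T^{\mu\nu}=0$, and by the facts recalled in section 3.1 Einstein's equations hold. The decay of the data follows from $u_*\in\cS^1$ and $\p u_*=\widehat{\p u_*}\in r^{-1}\cS^1$. The other assertions hold for $(w_a,u_a)$ and are not affected by negligible changes. Theorem 1 is proved.

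\section{Radiation and its Reaction}

The lowest radiative terms are determined by the moments of the Newtonian density,
\[
I_{ij}(t)=\int\rho_0\,x^ix^j\,dx,\qquad Q_{ij}=I_{ij}-\tfrac13\delta_{ij}I_{kk}.
\]
A superscript in parentheses counts time derivatives.

\medskip
{\bf Theorem 2.} {\sl The solutions constructed in section 5 have the following properties.

1.) Uniformly for $(t,\eps x)$ in compact subsets of $\{0<|y|\le t\le T\}$,
\begin{equation}
\delta^{ij}-\fg^{ij}=\frac{2\eps^4}{|x|}\,I^{(2)}_{ij}(t-\eps|x|)+O(\eps^{6-\delta}). \label{quad}
\end{equation}
The first term is of order $\eps^5$ there.

2.) After a change of the coordinates $(t,x)$ of size $O(\eps^{5-\delta})$ near the fluid,
\begin{equation}
w=w_0+\eps^2w_2+\eps^4w_4+\eps^5w_5+O(\eps^{6-\delta}) \label{w5}
\end{equation}
on $\Omega$, with all derivatives, for $t$ in any compact subinterval of $(0,T)$. The coefficients do not depend on $\eps$, and $w_5$ solves the linearized Newtonian equations driven by the Burke--Thorne acceleration:
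\begin{equation}
Lw_5=\Big(0,\ -\tfrac25\,Q^{(5)}_{ij}x^j\Big). \label{BT}
\end{equation}

3.) Let $\mathcal E_5$ be the coefficient of $\eps^5$ in the energy $\mathcal E=\frac12\int(\rho|v|^2+\ell p-\rho\,\cN\rho)\,dx$, evaluated on (\ref{w5}). Then
\begin{equation}
\frac d{dt}\Big[\mathcal E_5+\tfrac15\big(Q^{(4)}_{ij}Q^{(1)}_{ij}-Q^{(3)}_{ij}Q^{(2)}_{ij}\big)\Big]=-\tfrac15\,Q^{(3)}_{ij}Q^{(3)}_{ij}. \label{loss}
\end{equation}}
\medskip

These formulae are classical, and so is the kind of coordinate change we use; see \cite{Bu,Th} and chapter 12 of \cite{PW}. What we prove is that exact solutions obey them. Since we already know that the expansions exist, we only have to identify their coefficients.

\subsection{The Wave Zone}

Here we work with $(w_a,u_a)$, which is defined on all of $J$ and has on $[0,T]$ the same expansions as the exact solution. By (\ref{tau}) and (\ref{Lambda}),
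\begin{gather*}
\hat\tau^{ij}\in\eps^2S^{ij}+\eps^3r^{-2}\cP^1,\\
S^{ij}=\rho_0v_0^iv_0^j+p_0\delta_{ij}+\frac1{4\pi}\Big(\p_iU\p_jU-\tfrac12\delta_{ij}|\nabla U|^2\Big),
\end{gather*}
where for $t<0$ we use the extension of $w_0$. Hence, up to a negligible term, $\psi_a=\eps^2\cG(\chi S)+\eps^3\psi'$, where $\psi'\in\cP^3$ vanishes for $t\le-1/2$.

Define $M_{ij}(t)$ by $M_{ij}^{(2)}=2\chi\int S^{ij}dx$, with $M_{ij}=0$ for $t\le-1/2$. For $t\ge0$ the Newtonian equations give $\p_t\rho_0+\p_i(\rho_0v_0^i)=0$ and $\p_t(\rho_0v_0^i)+\p_jS^{ij}=0$. Since $S=O(r^{-4})$, two integrations by parts give $M^{(2)}=I^{(2)}$ for $t\geq0$. We put
\begin{equation}
W^{ij}=\frac{M^{(2)}_{ij}(t-|y|)}{2|y|},\quad
W^{0i}=-\p_j\frac{M^{(1)}_{ij}(t-|y|)}{2|y|},\quad
W^{00}=\p_i\p_j\frac{M_{ij}(t-|y|)}{2|y|}, \label{W}
\end{equation}
the derivatives being taken in $y$. We claim:

\medskip
{\bf (C)} {\sl The terms of order $n\le3$ in the wave zone expansion of $u_a$ add up to $\eps^3W$, apart from terms in the components $\phi^\mu$ whose coefficients are finite sums of homogeneous harmonic functions of $y$ of negative degree.}
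\medskip

In the wave zone $u_a=O(\eps^{1-\delta})$, and each derivative $\p$ gives a factor $\eps$. So $\hat\tau=O(\eps^{6-\delta})$ there. Dividing (\ref{hat}) by $\eps^2$, with the factor $\chi$ inserted in the first line, we see that for $n\le3$, $t\in J$ and $y\ne0$ the coefficients $u_a^{nk}$ satisfy
\begin{equation}
(\Delta_y-\p_t^2)\psi^{ij}=0,\qquad\Delta_y\phi^i=-\p_t\p_j\psi^{ij},\qquad\Delta_y\phi^0=\p_i\p_j\psi^{ij}. \label{flat}
\end{equation}
The field $W$ satisfies the same equations.

For $y\neq0$ we have
\[
\eps^{-1}\cG(\chi S^{ij})(t,y/\eps)=\int\frac{(\chi S^{ij})(t-|y-\eps x'|,x')}{|y-\eps x'|}\,dx'\ \longrightarrow\ W^{ij}(t,y).
\]
Indeed, dominated convergence applies where $\eps|x'|\le|y|/2$, and the rest of the integral is $O(\eps)$. So the coefficients of $\psi_a$ of order at most two vanish, and those of order three differ from the ones of $\eps^3W^{ij}$ by the coefficients $\psi'^{\,0k}$. The latter solve the wave equation for $y\ne0$. They have degree $0$ at the origin, so they solve it across the origin as distributions. As they vanish for $t\le-1/2$, they are zero.

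By (\ref{flat}), the coefficients of order at most three of $\phi_a^\mu-\eps^3W^{0\mu}$ are now harmonic for $y\ne0$. They tend to zero at infinity and grow at most like a power at the origin, so they have the stated form. This proves (C). Since $\delta^{ij}-\fg^{ij}=4\eps^2\psi^{ij}$, it also proves (\ref{quad}).

\subsection{The Near Zone}

We now compute with the near zone series of the exact solution, on $[0,T]$. The coefficient of $\eps^n$ is regarded as a polynomial in $\log\eps$, and $O(\eps^n)$ stands for a series beginning at order $n$.

The reflection $x^0\to-x^0$ shows that the equations are invariant under $\eps\to-\eps$, $u^{0i}\to-u^{0i}$. We call a term {\sl symmetric} if it has no logarithm and is invariant under this substitution, and {\sl anomalous} otherwise. A superscript ``$-$'' denotes the anomalous part. Symmetric terms alone produce only symmetric terms in the equations. So $(w^-,u^-)$ solves the equations linearized at the symmetric part, up to terms at least quadratic in $(w^-,u^-)$. It has no term of order zero.

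The growth of $u^-$ is fixed by matching. A term $\eps^n|x|^q$ has order $n-q$ in the wave zone, so the terms with $q\ge n-3$ are given by (C). The anomalous terms of $\eps^3W$ come from the part
\[
-M^{(1)}-\tfrac16M^{(3)}|y|^2-\tfrac1{120}M^{(5)}|y|^4-\dots
\]
of the expansion of $M(t-|y|)/|y|$. We obtain
\begin{equation}
u_n^-=\Pi_n+O\big(|x|^{n-4+\delta}+|x|^{-1}\big),\qquad|x|\to\infty, \label{growth}
\end{equation}
where $\Pi_1=\Pi_2=0$ and the nonzero components of $\Pi_3$, $\Pi_4$, $\Pi_5$ are
\begin{gather*}
\Pi_3^{00}=-\tfrac16I^{(3)}_{kk},\qquad\Pi_3^{ij}=-\tfrac12I^{(3)}_{ij},\qquad\Pi_4^{0i}=\tfrac16I^{(4)}_{ij}x^j,\\
\Pi_5^{00}=-\tfrac1{60}\big(I^{(5)}_{kk}|x|^2+2I^{(5)}_{ij}x^ix^j\big),\qquad\Pi_5^{ij}=-\tfrac1{12}I^{(5)}_{ij}|x|^2 .
\end{gather*}

We show by induction that for $n\le4$
\begin{equation}
w_n^-=0,\qquad u_n^-=\Pi_n+c_n(t),\qquad c_n=0\ \hbox{ for }n\le3. \label{low}
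\end{equation}
Assume this for the orders below $n$. The quadratic terms do not contribute at order $n$. Nor do the terms in which $u^-$ is multiplied by $\eps^2$. So $F=0$ gives $\Delta u_n^-=-4\pi\rho_n^-e$, where $\rho_n^-$ is the variation of the density belonging to $w_n^-$. By (\ref{growth}) and Liouville's theorem,
\[
u_n^-=\Pi_n+c_n(t)+(\cN\rho_n^-)\,e,
\]
with $c_n=0$ for $n\le3$. Now $\Pi_3$ and $c_4$ do not depend on $x$, $\Pi_3^{0i}=0$, and $\Pi_4$ has only $0i$ components. So by (\ref{B0}) none of them contributes to the fluid equations before order five. Hence $Lw_n^-=0$, and since $w_n^-(0)=0$ we get (\ref{low}).

We insert (\ref{low}), and (\ref{growth}) for $n=5$, into (\ref{metric}). The quadratic terms omitted in (\ref{metric}) first contribute at order $\eps^7$, through products of $U$ and $\Pi_3$, which decay. With certain functions $c_{\mu\nu}(t)$ we get
\begin{align*}
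g^-_{00}&=-\tfrac43\eps^5I^{(3)}_{kk}+\eps^6c_{00}-\eps^7\Big(\tfrac15I^{(5)}_{kk}|x|^2+\tfrac1{15}I^{(5)}_{ij}x^ix^j+O(|x|^{1+\delta})\Big)+O(\eps^8),\\
g^-_{0i}&=\eps^6\big(c_{0i}-\tfrac23I^{(4)}_{ij}x^j\big)+O(\eps^7),\\
g^-_{ij}&=-2\eps^5Q^{(3)}_{ij}+\eps^6c_{ij}+O(\eps^7).
\end{align*}

Most of this can be transformed away. We pull the solution back by $x^\mu\mapsto x^\mu+Z^\mu$, where
\begin{align*}
Z^0&=-\tfrac23\eps^4I^{(2)}_{kk}+\eps^6\Big(\tfrac12Q^{(4)}_{ij}x^ix^j-\tfrac13I^{(4)}_{ij}x^ix^j+(c_{0i}+\dot\xi^i)x^i\Big),\\
Z^i&=\eps^5\big(Q^{(3)}_{ij}x^j+\xi^i\big).
\end{align*}
The translation $\xi(t)$, a polynomial in $\log\eps$ with $\xi(0)=\dot\xi(0)=0$, is still to be chosen. Note that $t$ changes by $\eps Z^0=O(\eps^5)$. To the orders considered the metric changes by $\mathcal L_Zg$, and the symmetric terms are not affected. The part $\mathcal L_Z(g-\eta)$ is $O(\eps^7)$, and by (\ref{metric}) the coefficient of $\eps^7$ in its $00$ component decays at infinity. Adding
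\[
(\mathcal L_Z\eta)_{00}=-2\p_0Z^0,\qquad(\mathcal L_Z\eta)_{0i}=\p_0Z^i-\p_iZ^0,\qquad(\mathcal L_Z\eta)_{ij}=2\eps^5Q^{(3)}_{ij},
\]
we find in the new coordinates
\begin{equation}
g^-_{00}=\eps^6c_{00}+\eps^7k+O(\eps^8),\qquad g^-_{0i}=O(\eps^7),\qquad g^-_{ij}=\eps^6c_{ij}+O(\eps^7), \label{new}
\end{equation}
where, up to $O(|x|^{1+\delta})$,
\[
k=-\tfrac15I^{(5)}_{kk}|x|^2+\big(\tfrac23-\tfrac1{15}\big)I^{(5)}_{ij}x^ix^j-Q^{(5)}_{ij}x^ix^j=-\tfrac25Q^{(5)}_{ij}x^ix^j .
\]

In the new coordinates $w^-=\eps^5w_5+O(\eps^6)$. Let $\rho_5$ be the corresponding variation of the density. The $00$ component of Einstein's equations says that $R_{00}=4\pi\eps^2\rho$, up to terms with a factor $\eps^4$. By (\ref{new}) its anomalous part of order seven is $\Delta k=-8\pi\rho_5$. Since $Q$ is trace free, Liouville's theorem gives
\[
k=2\cN\rho_5-\tfrac25Q^{(5)}_{ij}x^ix^j+a(t)+a_i(t)x^i .
\]
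The translation $\xi$ enters $k$ through $-2\ddot\xi^ix^i$ and through decaying terms. We choose it so that $a_i=0$.

By (\ref{new}) the anomalous parts of all Christoffel symbols are $O(\eps^7)$. In (\ref{euler}) they are multiplied by at most $\eps^{-1}$, with the single exception of $\Gamma^i_{00}$, whose anomalous part is $-\frac12\eps^7\p_ik+O(\eps^8)$. So at order five the only anomalous contribution of the metric to (\ref{euler}) is the acceleration
\[
\tfrac12\p_ik=\p_i\cN\rho_5-\tfrac25Q^{(5)}_{ij}x^j .
\]
This is (\ref{BT}).

It remains to exclude logarithms from $w_5$. Its initial value comes only from the change of coordinates, and has no logarithm because $\xi(0)=\dot\xi(0)=0$. So the coefficient of each positive power of $\log\eps$ solves $Lw'=0$ in $\Omega$ with zero data. The lateral boundary of $\Omega$ moves with $v_0$, and $\alpha_0$ vanishes near it, so it does not contribute to the $L^2$ energy identity for $L$. These coefficients therefore vanish in $\Omega$. The symmetric terms of $w$ are even in $\eps$, and (\ref{w5}) follows.

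Finally, an additional acceleration $a$ in (\ref{newton}) changes $\mathcal E$ at the rate $\int\rho\,v\cdot a$. Linearizing this identity and using (\ref{BT}) we get
\[
\dot{\mathcal E}_5=-\tfrac25Q^{(5)}_{ij}\int\rho_0v_0^ix^j\,dx=-\tfrac15Q^{(5)}_{ij}Q^{(1)}_{ij},
\]
which is equivalent to (\ref{loss}). Theorem 2 is proved.

\section{Conclusion}

We have shown that for these fluids there is no obstruction to initialization in the asymptotically flat case, at any order. This answers, in harmonic coordinates, the question left open in \cite{FR}. Each Newtonian solution is the limit of a single relativistic family which has a post-Newtonian expansion to all orders, and this family emits waves and loses energy as the quadrupole formulae predict. There is no conflict with the difficulties described in \cite{Ol10,Re92a}. They concern power series in $\eps$ whose coefficients decay at infinity, whereas our data vary on the two scales $x$ and $\eps x$, and their near zone coefficients grow.

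The results have three limitations.

First, as in \cite{Ol07,Ol09,Ol12}, the fluid is smooth in Makino's variables. Its boundary is then in free fall, and static stars are excluded \cite{Re92b}. Statement (A) does not involve the matter, but other models would need their own versions of (\ref{lin}) and (B).

Second, the time interval is fixed as $\eps\to0$. It covers a finite number of wavelengths, and it is much shorter than the time $\eps^{-5}$ over which the reaction changes the motion appreciably. We impose no condition at past null infinity. Its place is taken by the retarded integral (\ref{Psi}) over an artificial past. The higher coefficients may depend on that past, as one expects from the formal theory of tails \cite{BD88}, but the laws (\ref{quad}), (\ref{BT}) and (\ref{loss}) do not.

Third, the series are asymptotic, and we say nothing about their convergence. Nor have we proved that any logarithmic coefficient is different from zero. Formal calculations place the first logarithm in the equations of motion at order $\eps^8$ \cite{BD88}, and it would be of interest to confirm this for the solutions constructed here.

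\appendix
\section{Two Model Problems}

We prove the two facts used in section 2.

\medskip
{\sl (a) If $f(t,x)$ is smooth and has degree $-2$ at infinity, there is $v\in\cA$ with $\Delta v=f$.

(b) Let $\lambda=0$ or $1$. Let $f(t,y)$ be smooth for $y\neq0$, have degree $-1$ at the origin, and obey the bounds of $\cB^3$ at infinity. If $\lambda=1$ let it vanish near $t=-1$. Then $(\Delta-\lambda\p_t^2)(V_0+V_1)=f$ for $y\ne0$, where $V_0\in\cB^{1+2\lambda}$ is smooth, and $V_1$ has bounded support and degree $1$ at the origin.

In both cases the solutions vanish near $t=-1$ if $f$ does.}
\medskip

Let $p$ be an integer, let $s=\log|x|$, and let $g$ be a polynomial in $s$ whose coefficients are smooth functions on $J\times S^2$. Then
\[
\Delta(|x|^pg)=|x|^{p-2}\big(\p_s^2+(2p+1)\p_s+p(p+1)+\Delta_{S^2}\big)g .
\]
The operator in brackets maps the space of such polynomials onto itself. On the orthogonal complement of the kernel of $p(p+1)+\Delta_{S^2}$ it is inverted by a finite Neumann series, since $\p_s$ lowers the degree in $s$. On the kernel it equals $\p_s(\p_s+2p+1)$, which is onto. The right inverse so obtained acts at fixed $t$.

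For (a) we solve in this way for each term of the expansion of $f$, with $p=0,-1,\dots$, and sum the solutions asymptotically with cutoffs in $x$. The remaining source decays faster than any power, with all derivatives. Its Newtonian potential has the usual multipole expansion, and so lies in $\cA$.

For (b) we solve successively for $p=1,2,\dots$. This is possible because $\p_t^2$, applied to a term with exponent $p$, only affects the equation for the exponent $p+2$. Let $V_1$ be an asymptotic sum of these terms, formed with cutoffs in $y$. The remaining source vanishes to infinite order at the origin, so it is smooth, and it obeys the bounds of $\cB^3$. We take for $V_0$ its Newtonian potential if $\lambda=0$, and its retarded potential if $\lambda=1$, divided by $-4\pi$. The required decay is the estimate for $\cS$ in section 2, taken at $\eps=1$, whose proof did not use this appendix.

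\end{document}
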